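\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Strong solutions of the fractional heat equation]{The sharp threshold for strong solutions of the stochastic fractional heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the equation $\partial_t u=-(-\Delta)^{\alpha/2}u+u^\gamma\dot W$ on the line has a nonnegative strong solution, for $1<\alpha<2$ and $\frac12\le\gamma<1$. If $\gamma<\frac{\alpha+1}{2\alpha}$, there is none from any nonzero bounded, continuous, integrable initial condition, and pathwise uniqueness fails. This covers the Konno--Shiga equation for the density of the super-$\alpha$-stable process. If $\gamma\ge\frac{\alpha+1}{2\alpha}$, pathwise uniqueness holds. One step in the negative result parallels an idea of Cox and Robinson: the angle of a planar martingale that leaves the origin reaches equilibrium instantly.
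\end{abstract}

\maketitle

\section{Introduction}

This article concerns nonnegative solutions of the stochastic fractional heat equation on the line. Let $\alpha\in(1,2)$, write $\cL=-(-\Delta)^{\alpha/2}$, let $\dot W$ be a space-time white noise, and consider
\begin{equation}\label{eq:main}
 \partial_t u=\cL u+u^\gamma\dot W;\qquad u(0,\cdot)=u_0 .
\end{equation}
Konno and Shiga \cite{KS} showed in 1988 that the density of the super-$\alpha$-stable process solves \eqref{eq:main} with $\gamma=\frac12$. That solution is unique in law, which leaves the question of whether the noise determines it. For $\alpha=2$, the case of super-Brownian motion, this long-standing question was recently answered in the negative by Li and Sun \cite{LS}, for a particular initial condition. To our knowledge it has remained open for every $\alpha<2$.

We answer it for all $\alpha\in(1,2)$ and all $\gamma\in[\frac12,1)$. The dividing exponent is
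\[
 \gamma_c:=\frac{\alpha+1}{2\alpha}.
\]

\subsection{Main results}

Our main result is the following dichotomy. Solutions are defined in Section~\ref{sec:org}.

\begin{theorem}\label{thm:main}
Let $\alpha\in(1,2)$, $\gamma\in[\frac12,1)$ and $T>0$. Let $u_0\ge0$ be bounded, continuous, integrable and not identically zero. Then \eqref{eq:main} has a nonnegative weak solution on $[0,T]$. Moreover,
\begin{itemize}
\item if $\gamma<\gamma_c$, no nonnegative solution is strong, and pathwise uniqueness fails among nonnegative solutions;
\item if $\gamma\ge\gamma_c$, pathwise uniqueness holds and the solution is strong.
\end{itemize}
\end{theorem}

Since $\gamma_c>\frac34$, the first case always includes the square root.

\begin{corollary}\label{cor:KS}
For every $\alpha\in(1,2)$ and every $u_0$ as above, the Konno--Shiga equation $\partial_tu=\cL u+\sqrt u\,\dot W$ has no nonnegative strong solution on any time interval $[0,T]$.
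\end{corollary}

Both halves of Theorem~\ref{thm:main} are proved for general coefficients, in Theorems~\ref{thm:neg} and~\ref{thm:pos}. Neither proof uses uniqueness in law or the branching property.

\subsection{Related equations in the literature}

\subsubsection{The heat equation}
Let $\alpha=2$, so that $\gamma_c=\frac34$. Mytnik and Perkins \cite{MP} proved pathwise uniqueness for H\"older coefficients of order above $\frac34$, and Li, Xiong and Yang \cite{LXY} reached the order $\frac34$. Mueller, Mytnik and Perkins \cite{MMP} proved non-uniqueness for $\frac12\le\gamma<\frac34$, but their solutions change sign.

For nonnegative solutions, non-uniqueness was first obtained after adding an immigration term, by Burdzy, Mueller and Perkins \cite{BMP} for $\gamma<\frac12$ and by Chen \cite{Chen} for $\gamma=\frac12$. Li and Sun \cite{LS} treat $\gamma=\frac12$ without immigration, from a tent-shaped initial condition. Theorem~\ref{thm:main} also has no immigration term. It allows general initial conditions and locates the exact threshold within the class of nonnegative solutions. It does not include $\alpha=2$.

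\subsubsection{Volterra equations}
Mytnik and Salisbury \cite{MS} found an analogous sufficient condition for pathwise uniqueness of Volterra equations with a fractional kernel. Huber \cite{Hub} and Neuman \cite{Neu} recently proved non-uniqueness for the rough square-root equation, and \cite{XZ,Ker} treat further exponents below the threshold of \cite{MS}.

From this line of work, and especially from \cite{MMP,Chen}, we take the idea of conditioning a small cluster to survive and showing that a second solution cannot follow it. The nonlocal spatial equation raises its own difficulties. Its only immigration comes from the jumps of the solution's own mass. Clusters leak mass instantly to all distances, and many of them grow at the same time.

\subsection{Planar martingales leaving the origin}

Cox and Robinson \cite{CR} study an SDE for a planar martingale $\xi$ started at the origin. Its angle runs on the clock $\int|\xi_t|^{-2}\,dt$, which diverges at time zero. The angle is therefore in equilibrium at every positive time, and its value is information that the driving noise does not contain. For a second family of SDEs they prove this by following the angle between the hitting times of dyadic radii.

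We find such a martingale inside \eqref{eq:main}. Take two solutions $X$ and $Y$ whose noises have correlation $\rho<1$, a device used by Tsirelson \cite{Tsi} and Warren \cite{War}. There are points at which both solutions vanish. Jumps keep depositing mass near such points, and occasionally a deposit grows into a macroscopic cluster. The local masses of $X$ and $Y$ then form, up to drift terms, a martingale in the quadrant that starts close to the origin.

We condition the first coordinate to grow and follow it through dyadic scales. As in \cite{CR}, the angle has unlimited time to reach equilibrium. Since $\rho<1$, the equilibrium is now an axis of the quadrant. When $\gamma<\gamma_c$, the cluster grows too quickly for later deposits to turn the angle back. So $X$ acquires a cluster that $Y$ lacks, with a probability that does not vanish as $\rho\uparrow1$. This is impossible for a function of the noise.

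\subsection{Organisation of the article}\label{sec:org}

Section~\ref{sec:neg} rules out strong solutions for $\gamma<\gamma_c$. Section~\ref{sec:pos} proves pathwise uniqueness for $\gamma\ge\gamma_c$. In Section~\ref{sec:app} we deduce Theorem~\ref{thm:main} and state some open questions.

We fix $T>0$ throughout. Filtrations satisfy the usual conditions. We write $\ip fg=\int fg\,dy$ and $[\,\cdot\,]$ for quadratic variation. The semigroup of $\cL$ is $P_t$, and its kernel $p_t$ satisfies $\int p_t^2\,dy=Ct^{-1/\alpha}$. For $\alpha<2$,
\[
 \cL f(y)=c_\alpha\int_0^\infty\big(f(y+h)+f(y-h)-2f(y)\big)h^{-1-\alpha}\,dh .
\]
Let $\sigma$ be continuous with at most linear growth. A \emph{(weak) solution} of
\begin{equation}\label{eq:gen}
 \partial_tu=\cL u+\sigma(u)\dot W;\qquad u(0,\cdot)=u_0
\end{equation}
consists of a white noise $W$ for some filtration $(\cF_t)$, in the sense of \cite{Walsh}, and a continuous adapted field $u$ on $[0,T]\times\R$ such that $\sup_{t,x}\E[u_t(x)^2]<\infty$ and
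\[
 u_t(x)=P_tu_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)\,\sigma(u_s(y))\,W(ds,dy).
\]
The solution is \emph{strong} if $u$ is adapted to the filtration of $W$. We use two known results.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} If $\sigma$ is Lipschitz with $\sigma(0)=0$, and $u_0\ge0$ is bounded and measurable, then the unique mild solution of \eqref{eq:gen} is nonnegative. This is a special case of the comparison principle of \cite{CK}.
\item\label{K2} Weak existence and pathwise uniqueness imply that every solution is strong, also within the class of nonnegative solutions. This is the Yamada--Watanabe theorem in the form of \cite{Kurtz}.
\end{enumerate}

\section{An SPDE with no strong solution}\label{sec:neg}

In this section $\alpha\in(1,2)$, $\gamma\in[\frac12,\gamma_c)$, and $u_0$ is as in Theorem~\ref{thm:main}. The coefficient $\sigma\colon[0,\infty)\to[0,\infty)$ is continuous, has at most linear growth, and satisfies
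\begin{equation}\label{eq:H}
 \sigma(0)=0,\qquad \sigma(v)^2\ge c_0\min(v,v^{2\gamma})\quad\text{for some }c_0>0 .
\end{equation}

\begin{theorem}\label{thm:neg}
Under these assumptions, no nonnegative solution of \eqref{eq:gen} is strong.
\end{theorem}

\begin{definition}
Let $\rho\in[0,1)$. A \emph{$\rho$-pair} consists of nonnegative solutions $X,Y$ of \eqref{eq:gen} on one filtered space. They are driven by $W$ and $W'=\rho W+\sqrt{1-\rho^2}\,W''$ respectively, where $W,W''$ are independent white noises for the filtration.
\end{definition}

The theorem will follow from a separation estimate that is uniform in $\rho$.

\begin{proposition}\label{prop:sep}
Let $\mu$ be the law of a nonnegative solution. There are $c_*>0$ and a compact interval $I$ such that, for every $\rho\in[0,1)$ and every $\rho$-pair with $X\sim\mu$,
\[
 \PP\Big(\sup_{[0,T]\times I}|X-Y|\ge c_*\Big)\ge c_* .
\]
\end{proposition}

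Fix such a pair. The constants $c,C$ may change from line to line. They may depend on $\alpha,\gamma,\sigma,u_0,T,\mu$, and any other dependence is shown by a subscript. We use the lower bound in \eqref{eq:H} only in the form
\begin{equation}\label{eq:young}
 v\le\delta+c_0^{-1}\delta^{1-2\gamma}\sigma(v)^2,\qquad v\ge0,\quad 0<\delta\le1 .
\end{equation}
Set
\[
 \beta=1+\alpha-2\alpha\gamma\in(0,1],\qquad \eta=\frac\beta4,\qquad
 \nu=1+\alpha+\eta,\qquad \theta=1+\alpha-\frac\eta2 ,
\]
and fix $\kappa>0$ with
\begin{equation}\label{eq:kappa}
 \kappa(\nu-1)<1,\qquad \kappa\nu>2\gamma,\qquad \kappa(\nu-1)\nu>1+\alpha .
\end{equation}
Any $\kappa$ slightly below $1/(\nu-1)$ will do, because $\nu>1+\alpha$ and
$\frac{\nu}{\nu-1}=1+\frac1{\alpha+\eta}>1+\frac{1-\beta}\alpha=2\gamma$.

\subsection{Properties of weak solutions}

Let $\omega(y)=(1+y^2)^{-(1+\alpha)/2}$ and $\omega_x=\omega(\cdot-x)$. Let $\cD$ be the set of $C^2$ functions $f$ for which $(|f|+|f'|+|f''|)/\omega$ is bounded. Fix a smooth function $\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$.

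\begin{lemma}\label{lem:test}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $|f|+|f'|+|f''|\le\omega$, then $|\cL f|\le C\omega$.
\item There are $C_1,c_1>0$ such that $\cL\chi\ge-C_1\chi+c_1\omega$.
\item If $u$ is a nonnegative solution and $f\in\cD$, then almost surely, for all $t$,
\[
 \ip{u_t}f=\ip{u_0}f+\int_0^t\ip{u_s}{\cL f}\,ds+\int_0^t\!\!\int f\,\sigma(u)\,W(ds,dy).
\]
The same holds, with $\partial_s+\cL$ in place of $\cL$, when $s\mapsto f_s\in\cD$ is continuously differentiable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use the bound on $f''$ where $h\le1$, and $\omega*\omega\le C\omega$ where $h>1$.

For (b), at a zero $y$ of $\chi$ we have $\cL\chi(y)=c_\alpha\int\chi(y+h)|h|^{-1-\alpha}dh\ge2c_1\omega(y)$ for some $c_1>0$. The set $\{\cL\chi\le c_1\omega\}$ is therefore a compact subset of $\{\chi>0\}$, and we can choose $C_1$.

For compactly supported $f$, (c) follows from the stochastic Fubini theorem and the continuity of both sides. For $0\le f\in\cD$, apply this to $f\chi(2^{-k}\cdot)$ and let $k\to\infty$. The left side converges monotonically. The right side converges uniformly in $t$, in probability, by (a), the moment bound and Doob's inequality. Every element of $\cD$ is a difference of nonnegative elements. The time-dependent form follows by integration by parts.
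\end{proof}

We next find points at which $X$ and $Y$ both vanish to high order. Zeros of the densities of stable superprocesses were studied by Hughes \cite{Hug} through singular solutions of the log-Laplace equation. Here an explicit test function takes the place of those solutions.

\begin{definition}
Given $A,a>0$, let $G(t,x)\in\cF_t$ be the event that $\ip{X_t}{\omega_x}\ge2a$ and
\begin{equation}\label{eq:quiet}
 \int(X_s+Y_s)(y)\Big\{\big((t-s)^\kappa\vee|y-x|\big)^{-\nu}+\omega_x(y)\Big\}\,dy\le A
 \quad\text{for all }s\in[0,t].
\end{equation}
On this event we call $(t,x)$ \emph{quiet}.
\end{definition}

\begin{lemma}\label{lem:quiet}
There are $A,a>0$, $t_0\in(0,T/3)$ and $x_0\in\R$, not depending on $\rho$ or $Y$, such that $\PP(G(t,x))\ge\frac12$ for all $(t,x)\in[t_0,2t_0]\times[x_0,x_0+1]$.
\end{lemma}

\begin{proof}
Let $F>0$ be smooth with $F(\xi)=|\xi|^{-\nu}$ for $|\xi|\ge1$. For $s<t\le1$, put $h=t-s$, $b=h^\kappa$ and
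\[
 \psi_s(y)=b^{-\nu}F\big((y-x)/b\big)+\omega_x(y).
\]
This function is comparable to the expression in braces in \eqref{eq:quiet}. It depends on $s$ only in the interval $B_s=\{|y-x|\le b\}$, so $|\partial_s\psi|\le Ch^{-1}b^{-\nu}\one_{B_s}$. Lemma~\ref{lem:test}(a) and scaling give
\[
 |\c L\psi|\le Cb^{1-\nu}(b\vee|y-x|)^{-1-\alpha}+C\omega_x\le C'b^{1-\nu}\psi .
\]
By \eqref{eq:kappa}, $b^{1-\nu}$ is integrable in $s$. Hence, for small $t$, the factor $e_s=\exp(-C'\int_0^sb^{1-\nu})$ lies in $[\frac12,1]$, and
\[
 (\partial_s+\cL)(e\psi)\le Ch^{-1}b^{-\nu}\one_{B_s}.
\]

Let $S_s=\ip{X_s+Y_s}{e_s\psi_s}$ for $s<t$, and let $J$ be its local martingale part. Since $\rho\ge0$ and $\sigma\ge0$,
\[
 \frac{d[J]}{ds}\ge cb^{-2\nu}\int_{B_s}\big(\sigma(X)^2+\sigma(Y)^2\big)\,dy .
\]
Applying \eqref{eq:young} with $\delta=h$, we see that the drift of $S$ is at most
\[
 Cb^{1-\nu}\,ds+Ch^{\kappa\nu-2\gamma}\,d[J].
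\]
For small $t$, the last coefficient is at most $\frac12$ by \eqref{eq:kappa}. Thus
\[
 0\le S\le\epsilon+J+\tfrac12[J],\qquad\text{where }\epsilon=S_0+Ct^{1-\kappa(\nu-1)}.
\]
The local martingale $e^\epsilon-\exp(-J-\frac12[J])$ is therefore at least $e^\epsilon(1-e^{-S})\ge0$. It starts from $e^\epsilon-1$, so the maximal inequality gives
\[
 \PP\Big(\sup_{s<t}S_s>1\Big)\le\frac{1-e^{-\epsilon}}{1-e^{-1}}\le2\epsilon .
\]
Off this event, \eqref{eq:quiet} holds with a constant $A$ depending only on $F$. The endpoint $s=t$ is covered by Fatou's lemma.

Now choose $t_0$ so small that, for $t\le2t_0$, the above applies, $Ct^{1-\kappa(\nu-1)}\le\frac1{16}$, and
$\PP(\ip{X_t}\omega\ge\frac12\ip{u_0}\omega)\ge\frac34$. For $t\in[t_0,2t_0]$ we have $S_0\le Ct_0^{-\kappa\nu}\ip{u_0}{\omega_x}$. This tends to zero as $x\to\infty$, because $u_0$ is integrable. Choose $x_0$ so that $S_0\le\frac1{16}$ for $x\ge x_0$. Then \eqref{eq:quiet} has probability at least $\frac34$. Finally, $\omega_x\ge c\,\omega$ uniformly for $x\in[x_0,x_0+1]$, which determines $a$.
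\end{proof}

\subsection{Growth of a cluster}\label{sec:trial}

Fix $(t,x)$ as in Lemma~\ref{lem:quiet}, and write $G=G(t,x)$. On $G$ we run a \emph{trial}, which follows the mass of $X$ near $x$ through stages $0,\dots,n$. It involves constants $A_1$, $K$ and $r_*\le\frac14$, to be chosen in that order and independently of $\rho$. The integer $n$ is chosen last and may depend on $\rho$. For $j\ge0$, set
\[
 r_j=2^{j-n}r_*,\qquad \eps_j=r_j^{\nu-1},\qquad \ell_j=r_j^\theta,\qquad
 z=\tfrac12c_1a\,r_0^\nu .
\]
These are the width, the allowed duration and the target mass of stage $j$, and the initial mass. We take $3\eps_n\le t_0$, and $n$ so large that $2z<\ell_0$. Define
\[
 \chi_j(y)=\chi\big((y-x)/r_j\big),\qquad w_j(y)=(1-\chi_{j+1}(y))\,|y-x|^{-1-\alpha}.
\]
On the support of $\chi_j$ we have $\chi_{j+1}=1$ and $w_j=0$. After rescaling by $r_j$, both $\chi_{j+1}$ and $r_j^{1+\alpha}w_j$ are fixed elements of $\cD$ whose sum is at least $c\,\omega$. Lemma~\ref{lem:test} thus gives, for $j\le n$,
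\begin{gather}
 \cL\chi_j\ge-C_1r_j^{-\alpha}\chi_j+c_1r_j\omega_x,\label{eq:sub}\\
 |\cL\chi_{j+1}|+r_j^{1+\alpha}|\cL w_j|\le C\big(r_j^{-\alpha}\chi_{j+1}+r_jw_j\big).\label{eq:leak}
\end{gather}
Directly from the definitions,
\begin{equation}\label{eq:jump}
 w_{j+1}\le w_j,\qquad 0\le\chi_{j+2}-\chi_{j+1}\le(8r_j)^{1+\alpha}w_j .
\end{equation}

Stage $0$ begins at $\tau_0=t$. Write $j(s)$ for the current stage, taken right-continuous. Put $\Theta_s=\int_t^sr_{j(v)}^{-\alpha}\,dv$ and
\[
 Z_s=z+\int_t^s\!\!\int e^{C_1\Theta_v}\chi_{j(v)}(y)\,\sigma(X_v(y))\,W(dv,dy).
\]
Stage $j$ ends at the time $\tau_{j+1}$ when $Z$ first hits $\ell_j$. If $j<n$, stage $j+1$ then begins. During stage $j$ we monitor
\[
 O=\ip{X+Y}{w_j},\qquad M=\frac{\ip{X+Y}{\chi_{j+1}}}{Z},\qquad R=\frac{\ip{Y}{\chi_{j+1}}}{Z}.
\]
Thus $O$ measures the mass outside the current window. In the language of the introduction, $Z$ is the radius and $R$ is the angle. The trial is \emph{aborted} as soon as one of the following occurs:
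\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $Z=0$ in stage $0$, or $Z\le2z$ in a later stage;
\item\label{A2} $\ip X{\omega_x}\le a$ in stage $0$;
\item\label{A3} $O\ge A_1$;
\item\label{A4} $M\ge K$;
\item\label{A5} some stage $j$ has lasted for time $\eps_j$.
\end{enumerate}
The trial is \emph{completed} if it reaches $\tau_{n+1}$ without being aborted. In either case, let $\zeta$ be the time at which it ends, and stop all processes at $\zeta$. Note that $\zeta\le t+2\eps_n$.

By \ref{A5}, $\Theta\le\sum_{j\le n}r_j^\eta\le Cr_*^\eta$. We take $r_*$ so small that $e^{C_1\Theta}\le2$. The process $e^{C_1\Theta}\ip X{\chi_{j(\cdot)}}$ can only jump upwards, so \eqref{eq:sub} yields
\begin{equation}\label{eq:lower}
 2\ip{X_s}{\chi_j}\ge Z_s-z+c_1r_0\int_t^s\ip{X_v}{\omega_x}\,dv
\end{equation}
throughout stage $j$, including at its end. In particular,
\begin{equation}\label{eq:peak}
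 \ip{X_{\tau_{j+1}}}{\chi_j}\ge\ell_j/4\qquad\text{whenever stage $j$ is finished.}
\end{equation}

The process $Z$ is a bounded nonnegative martingale. Define
\[
 d\QQ=\frac{Z_\zeta}{z}\,d\PP(\,\cdot\mid G).
\]
Under $\QQ$, $Z$ is strictly positive and is a time-changed three-dimensional Bessel process. Girsanov's theorem gives the following rules.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} $Z-\int Z^{-1}d[Z]$ and $1/Z$ are $\QQ$-local martingales.
\item\label{Q2} A continuous $\PP$-local martingale orthogonal to $Z$ is a $\QQ$-local martingale.
\item\label{Q3} If a continuous semimartingale $U$ has drift $g\,ds$ under $\PP$, then $U/Z$ has drift $(g/Z)\,ds$ under $\QQ$.
\end{enumerate}

\begin{lemma}\label{lem:complete}
There are $A_1$ and $K$ such that the following holds for all sufficiently small $r_*$ and all sufficiently large $n$, uniformly in $(t,x)$ and $\rho$.
\begin{enumerate}[label=\textup{(\alph*)}]
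\item The trial is completed with $\QQ$-probability at least $\frac34$.
\item From time $\tau_1$ on, $R\le K+1$, and $R$ is the sum of a continuous $\QQ$-local martingale and a process whose total variation has $\QQ$-expectation at most $\frac1{200}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:quiet} with $s=t$, we have $O_t\le CA$ and $\ip{X_t+Y_t}{\chi_1}\le(4r_0)^\nu A$. Hence $O_t\vee M_t\le C_2$ for a constant $C_2$. Write $\delta_*=C(A_1+K)r_*^{\eta/2}$, with $C$ large enough to bound the geometric sums below.

\emph{The outer mass.} Since $w_j\chi_j=0$, the martingale part of $O$ is orthogonal to $Z$. This includes the contribution of $Y$, because $W$ and $W'$ are uncorrelated on disjoint sets. So \ref{Q2} applies. The jumps of $O$ are nonpositive, by \eqref{eq:jump}. By \eqref{eq:leak}, its drift accumulated during stage $j$ is at most
\[
 C\eps_j\big(r_j^{-1-2\alpha}K\ell_j+r_j^{-\alpha}A_1\big)=C\big(Kr_j^{\eta/2}+A_1r_j^\eta\big).
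\]
As $O\ge0$, Fatou's lemma gives $\E^\QQ O_\zeta\le C_2+\delta_*$.

\emph{The two ratios.} By \ref{Q3} and \eqref{eq:leak}, the $\QQ$-drifts of $M$ and $R$ in stage $j$ are bounded in absolute value by
\[
 C\big(Kr_j^{-\alpha}+A_1r_j/Z\big).
\]
By \ref{Q1}, $1/Z$ is a supermartingale. The expected integral of $r_j/Z$ over stage $j$ is therefore at most $r_0^\nu/z=C$ for $j=0$, and at most $r_j^\nu/\ell_{j-1}\le Cr_j^{3\eta/2}$ for $j\ge1$. By \eqref{eq:jump}, the jumps of $M$ and $R$ at $\tau_{j+1}$ are at most
\[
 (8r_j)^{1+\alpha}A_1/\ell_j=CA_1r_j^{\eta/2}.
\]
So the finite variation parts of $M$ and $R$ have expected variation at most $C_3A_1+\delta_*$ in total, for a constant $C_3$, and at most $\delta_*$ from $\tau_1$ on. In particular, $\E^\QQ M_\zeta\le C_2+C_3A_1+\delta_*$.

Take $A_1=20(C_2+1)$ and $K=20(C_2+C_3A_1+1)$, and then $r_*$ so small that $\delta_*\le\frac1{200}$. This proves (b). By Markov's inequality, \ref{A3} and \ref{A4} each have $\QQ$-probability at most $\frac1{20}$.

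\emph{The duration of a stage.} Consider a time in stage $j$ that is before $\zeta$ and after $\tau_j+\eps_j/2$. Then $\ip X{\chi_j}\ge Z/4$ by \eqref{eq:lower}. For $j\ge1$ this uses $Z>2z$. For $j=0$ it uses the fact that the integral term in \eqref{eq:lower} is by then at least $z$. By the Cauchy--Schwarz inequality,
\[
 \ip X{\chi_j^2}\ge\frac{\ip X{\chi_j}^2}{\ip X{\chi_{j+1}}}\ge\frac Z{16K}.
\]
Apply \eqref{eq:young} with $\delta=Z/(128Kr_j)\le1$, and use $\int\chi_j^2\le4r_j$. We obtain
\begin{equation}\label{eq:clock}
 \frac{d[Z]}{ds}\ge\int\chi_j^2\sigma(X)^2\,dy\ge c_K\,r_j^{1-2\gamma}Z^{2\gamma}.
\end{equation}
Let $p=2-2\gamma\in(0,1]$. By \ref{Q1}, $Z^p$ has $\QQ$-drift $\frac12p(p+1)Z^{-2\gamma}d[Z]$. Hence the integral of $Z^{-2\gamma}d[Z]$ over stage $j$ has expectation at most $C\ell_j^p$. If \ref{A5} occurs in stage $j$, this integral is at least $c_Kr_j^{1-2\gamma}\eps_j/2$, by \eqref{eq:clock}. That event thus has $\QQ$-probability at most
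\[
 C_K\,\ell_j^p\,r_j^{2\gamma-1}\eps_j^{-1}=C_K\,r_j^{\beta-\eta-p\eta/2}\le C_K\,r_j^{\beta/2}.
\]
For small $r_*$, the sum over $j$ is at most $\frac1{20}$.

\emph{The remaining conditions.} Since $1/Z$ is a supermartingale, \ref{A1} has $\QQ$-probability at most $2z/\ell_0=Cr_0^{3\eta/2}$. By Lemma~\ref{lem:test}, the moment bound and Doob's inequality, \ref{A2} has $\PP$-probability at most $C\eps_0$. On that event $Z_\zeta\le\ell_0$, so its $\QQ$-probability is at most $C\eps_0\ell_0/z=Cr_0^{\alpha-\eta/2}$. Both bounds vanish as $n\to\infty$, and (a) follows.
\end{proof}

Call the trial \emph{successful} if it is completed and $R_\zeta\le\frac18$. Let $E(t,x)\subset G(t,x)$ be the event of success. The next lemma is the only place where we need $\rho<1$.

\begin{lemma}\label{lem:angle}
For each $\rho<1$ and all sufficiently large $n$, uniformly in $(t,x)$,
\[
 \PP(E(t,x))\ge\frac z{4\ell_n}.
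\]
\end{lemma}

\begin{proof}
All processes in this proof are considered from $\tau_1$ on, on the event that stage $0$ is finished. Let $m$ be the local martingale in Lemma~\ref{lem:complete}(b). It\^o's formula for $R^2$ gives
\[
 \E^\QQ[m]_\zeta\le(K+1)^2+\tfrac2{200}(K+1).
\]
Let $U$ be the martingale part of the numerator of $R$. It is an integral against $W'$, so $|d[U,Z]|\le\rho\,(d[U]\,d[Z])^{1/2}$. Therefore
\begin{equation}\label{eq:angle}
 d[m]=\frac{d[U]-2R\,d[U,Z]+R^2d[Z]}{Z^2}\ge(1-\rho^2)R^2\,\frac{d[Z]}{Z^2}.
\end{equation}

Let $H$ be the first time from $\tau_1$ on at which $R\le\frac1{200}$, with $H=\infty$ if there is none. Let $\Lambda=\int_{\tau_1}^{H\wedge\zeta}Z^{-2}d[Z]$ be the angular clock up to that time. By \eqref{eq:angle}, $\E^\QQ\Lambda\le C_{K,\rho}$, a bound that does not depend on $n$.

By \ref{Q1}, $\log(Z_{H\wedge\zeta}/\ell_0)$ is the sum of $\Lambda/2$ and a local martingale term with quadratic variation $\Lambda$. So $\E^\QQ|\log(Z_{H\wedge\zeta}/\ell_0)|\le C_{K,\rho}$ as well. If the trial is completed and $H=\infty$, this logarithm equals $n\theta\log2$. That event therefore has $\QQ$-probability at most $C_{K,\rho}/n$.

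After time $H$, Lemma~\ref{lem:complete}(b) and Fatou's lemma give $\E^\QQ[R_\zeta;H\le\zeta]\le\frac1{100}$. Hence $\QQ(H\le\zeta,\ R_\zeta>\frac18)\le\frac8{100}$. Together with Lemma~\ref{lem:complete}(a), this shows that $\QQ(E(t,x))\ge\frac12$ for large $n$. On $E(t,x)$ we have $Z_\zeta=\ell_n$, and so
\[
 \PP(E(t,x))=\PP(G)\,\QQ(E(t,x))\,\frac z{\ell_n}\ge\frac z{4\ell_n}.\qedhere
\]
\end{proof}

\subsection{Non-existence of strong solutions}

The lower bound in Lemma~\ref{lem:angle} is proportional to the area $\eps_0r_0$ of an initial cell. To add up these probabilities, we run a trial from each point of the grid
\[
 \Gamma=\big\{(t_0+k\eps_0,\ x_0+10\,l\,r_0):\ k,l\in\mathbb N_0,\ k\eps_0\le\eps_n,\ 10\,l\,r_0\le r_n\big\}.
\]

\begin{lemma}\label{lem:disjoint}
If $r_*$ is small enough, independently of $\rho$ and $n$, then the events $E(t,x)$, $(t,x)\in\Gamma$, are pairwise disjoint.
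\end{lemma}

\begin{proof}
Suppose that the trials from two distinct grid points $(t,x)$ and $(t',x')$, with $t\le t'$, are both completed. Denote their stage times by $\tau_j$ and $\tau_j'$. Let $d=|x-x'|$, and let $i\ge0$ be the least index with $d<20r_i$. Either $d=0$ and $i=0$, or $10r_i\le d<20r_i$ and $i<n$.

Assume first that $\tau_{i+1}\le t'$. This always holds if $d=0$, since then $t'\ge t+\eps_0$. Let $j\in[i,n]$ be the largest index with $\tau_{j+1}\le t'$. Then $t'-\tau_{j+1}\le\eps_{j+1}$, by \ref{A5} if $j<n$ and by the definition of $\Gamma$ if $j=n$. By \eqref{eq:peak}, at time $\tau_{j+1}$ the field $X$ has mass at least $\ell_j/4$ within distance $22r_j$ of $x'$. Since $(t',x')$ is quiet, \eqref{eq:quiet} and \eqref{eq:kappa} give
\[
 A\ge\tfrac14\ell_j\big(\eps_{j+1}^\kappa\vee22r_j\big)^{-\nu}
 \ge c\,r_j^{\theta-\kappa(\nu-1)\nu}\ge c\,r_*^{-\eta/2}.
\]
This is false for small $r_*$.

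Assume next that $\tau_{i+1}>t'$, so that $d\ge10r_i$. At time $\tau_{i+1}\wedge\tau'_{i+1}$ both trials are running, in stages at most $i+1$, and one of them has just finished stage $i$. By \eqref{eq:peak}, $X$ then has mass at least $\ell_i/4$ at distances between $8r_i$ and $22r_i$ from the centre of the other trial. At those distances the cutoff in that trial's weight $w_j$ vanishes. Its outer mass is therefore
\[
 O\ge\tfrac14\ell_i(22r_i)^{-1-\alpha}\ge c\,r_*^{-\eta/2}.
\]
For small $r_*$ this exceeds $A_1$, so that trial is aborted by \ref{A3}, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Fix $r_*$ as required by the preceding lemmas. Given $\rho$, take $n$ large. The grid has at least $\eps_nr_n/(10\eps_0r_0)$ points. By Lemmas~\ref{lem:angle} and~\ref{lem:disjoint}, some trial succeeds with probability at least
\[
 \frac{\eps_nr_n}{10\,\eps_0r_0}\cdot\frac z{4\ell_n}=\frac{c_1a}{80}\,r_*^{\nu-\theta}.
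\]
At the end of a successful trial, $\ip X{\chi_{n+1}}\ge\ell_n/4$ by \eqref{eq:peak}, while $\ip Y{\chi_{n+1}}\le\ell_n/8$. Since $\int\chi_{n+1}\le8r_*$, we have $X-Y\ge r_*^{\theta-1}/64$ somewhere in $I=[x_0-1,x_0+2]$. Neither bound depends on $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Identify a white noise with its sequence of Brownian coordinates in an orthonormal basis of $L^2(\R)$. It is then a random element of a Polish space. Suppose that a nonnegative strong solution exists. It has the form $\Phi(W)$ for a Borel map $\Phi$ into $C([0,T]\times\R)$.

Take independent white noises $W,W''$ and set $W'=\rho W+\sqrt{1-\rho^2}\,W''$. Then $X=\Phi(W)$ and $Y=\Phi(W')$ form a $\rho$-pair in the filtration of $(W,W'')$. As $\rho\uparrow1$, $W'\to W$ almost surely, while the law of $W'$ stays fixed. By Lusin's theorem, $\Phi(W')\to\Phi(W)$ in probability, uniformly on compact sets. This contradicts Proposition~\ref{prop:sep}.
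\end{proof}

\section{Pathwise uniqueness at and above the threshold}\label{sec:pos}

We now show that Theorem~\ref{thm:neg} cannot be extended to any larger exponent. In this section solutions may change sign.

\begin{theorem}\label{thm:pos}
Let $\alpha\in(1,2]$ and $\gamma\in[\gamma_c,1)$. Let $u_0$ be bounded and continuous, and suppose that $|\sigma(v)-\sigma(v')|\le L|v-v'|^\gamma$ for all $v,v'\in\R$. Then pathwise uniqueness holds for \eqref{eq:gen}.
\end{theorem}

For $\alpha=2$ the statement is due to \cite{MP,LXY}, and we claim nothing new in that case. We write the difference of two solutions as a difference of two nonnegative fields plus a small remainder. Differences of nonnegative fields are also used in \cite{MMP}, there to prove non-uniqueness.

Below, equations are understood in mild form with zero initial condition. Their solutions are predictable fields with second moments bounded on $[0,T]\times\R$. For Lipschitz coefficients, existence and uniqueness in this class follow by Picard iteration.

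\begin{lemma}\label{lem:positive}
Let $b$ be a bounded predictable field, and let $g\ge0$ be a predictable field with bounded second moments. Then the solution of $\partial_tv=\cL v+g+bv\dot W$ is nonnegative.
\end{lemma}

\begin{proof}
The solution depends continuously on $g$ in mean square, so we may assume that $g$ is bounded. Take a constant $B>\sup|b|$, and adjoin a white noise $\hat W$ independent of the original $\sigma$-field $\cF$. Then
\[
 d\tilde W=B^{-1}\big(b\,dW+\sqrt{B^2-b^2}\,d\hat W\big)
\]
defines a white noise for the enlarged filtration. Let $\tilde v$ solve $\partial_t\tilde v=\cL\tilde v+g+B\tilde v\dot{\tilde W}$. By linearity, $\tilde v_t=\int_0^t\tilde v^s_t\,ds$, where $\tilde v^s$ solves the equation without source, started from $g_s$ at time $s$. Each $\tilde v^s$ is nonnegative by \ref{K1}, applied conditionally on the past at time $s$. So $\tilde v\ge0$.

Conditioning on $\cF$ removes the integral against $\hat W$ and commutes with the integral against $W$. Hence $\E[\tilde v\mid\cF]$ solves the equation for $v$. By uniqueness, $v=\E[\tilde v\mid\cF]\ge0$.
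\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Let $X$ and $Y$ be solutions driven by the same noise. Put $D=X-Y$ and $\Xi=\sigma(X)-\sigma(Y)$, so that $\partial_tD=\cL D+\Xi\dot W$ and $|\Xi|\le L|D|^\gamma$. Fix $\lambda\ge1$. Since $\Xi$ is bounded in $L^{2/\gamma}(\PP)$ and $\gamma<1$, there is $N$ with
\[
 \sup_{t,x}\lambda^{2\gamma_c}\,\E[\Xi^2;|\Xi|>N]\le1/\lambda .
\]
Write $\Xi_N=\Xi\one_{\{|\Xi|\le N\}}$, and solve the system
\begin{align*}
 \partial_tv_1&=\cL v_1+\lambda f^++\Xi_N\frac{v_1}q\,\dot W,\\
 \partial_tv_2&=\cL v_2+\lambda f^--\Xi_N\frac{v_2}q\,\dot W,\\
 \partial_tf&=\cL f-\lambda f+\Upsilon\dot W,
\end{align*}
where $q=(|v_1|+|v_2|)\vee\lambda^{-1}$ and $\Upsilon=\Xi-\Xi_N(v_1+v_2)/q$. The coefficients are uniformly Lipschitz in $(v_1,v_2,f)$. Combining the three equations shows that
\[
 D=v_1-v_2+f .
\]
By Lemma~\ref{lem:positive}, $v_1,v_2\ge0$. Hence $|\Upsilon|\le|\Xi|$, and $\Upsilon=0$ unless $|\Xi|>N$ or $v_1+v_2<1/\lambda$. In the latter case $|\lambda D|\le1+|\lambda f|$. As $\gamma\ge\gamma_c$, it follows that
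\begin{equation}\label{eq:e}
 e_\lambda:=\lambda^{2\gamma_c}\,\E\Upsilon^2
 \le L^2\,\E\big[|\lambda D|^{2\gamma};\ |\lambda D|\le1+|\lambda f|\big]+1/\lambda .
\end{equation}
Extend $e_\lambda$ by zero outside $[0,T]\times\R$.

The function $e^{-2\lambda s}p_s(y)^2\one_{\{s>0\}}$ has integral $C\lambda^{1/\alpha-1}=C\lambda^{2\gamma_c-2}$. Normalise it to a probability density $\pi_\lambda$ on $\R^2$. By scaling, $\pi_\lambda$ is an approximate identity as $\lambda\to\infty$. The It\^o isometry gives
\begin{equation}\label{eq:f}
 \E(\lambda f)^2=C\,\pi_\lambda*e_\lambda\qquad\text{on }[0,T]\times\R .
\end{equation}
By \eqref{eq:e} and \eqref{eq:f}, the finite number $\varphi=\sup_{t,x}\E(\lambda f)^2$ satisfies $\varphi\le C(1+\varphi)^\gamma$. So $\varphi$ and $e_\lambda$ are bounded uniformly in $\lambda$.

In particular, $f\to0$ in $L^2(\PP)$ as $\lambda\to\infty$. At each $(t,x)$, the random variable inside the last expectation in \eqref{eq:e} is bounded in $L^{1/\gamma}(\PP)$. It vanishes off the event $\{0<|D|\le1/\lambda+|f|\}$, whose probability tends to zero. By H\"older's inequality, $e_\lambda\to0$ pointwise.

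Finally, let $k(s,y)=p_s(y)\one_{(0,T]}(s)$. Taking expectations in the equations for $v_1$ and $v_2$, and using the Cauchy--Schwarz inequality and \eqref{eq:f}, we get
\[
 \E(v_1+v_2)=k*\E|\lambda f|\le C\big((k*\pi_\lambda)*e_\lambda\big)^{1/2}.
\]
We have $k*\pi_\lambda\to k$ in $L^1(\R^2)$, and $e_\lambda\to0$ boundedly. So the right side tends to zero at every point. Thus $\E|D|\le\E(v_1+v_2)+\E|f|\to0$, and $X=Y$ by continuity.
\end{proof}

\section{Application to the super-stable process}\label{sec:app}

\subsection{Proof of the dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:KS}]
For $\gamma=\frac12$, the density of the super-$\alpha$-stable process is a nonnegative weak solution \cite{KS}. For general $\gamma$, weak existence follows from the usual compactness argument, given for $\alpha=2$ in \cite{Shi}, which we recall.

Approximate $|v|^\gamma$ locally uniformly by Lipschitz functions that vanish at zero and share a linear growth bound. The corresponding solutions are nonnegative by \ref{K1}. The Burkholder--Davis--Gundy and Gronwall inequalities bound each of their moments, uniformly in $(t,x)$ and in the approximation. These bounds give Kolmogorov's criterion for the stochastic convolutions, so the laws are tight in $C([0,T]\times\R)$. Any limit point solves the associated martingale problem, and hence \eqref{eq:main} on an extension of the probability space.

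If $\gamma<\gamma_c$, then $\sigma(v)=v^\gamma$ satisfies \eqref{eq:H}. By Theorem~\ref{thm:neg} no nonnegative solution is strong, and by \ref{K2} pathwise uniqueness fails among nonnegative solutions. If $\gamma\ge\gamma_c$, apply Theorem~\ref{thm:pos} and \ref{K2}. The corollary is the case $\gamma=\frac12$.
\end{proof}

Measurability with respect to $W$ is preserved under limits in probability. So, for $\gamma<\gamma_c$, no sequence of approximations built from the white noise alone can converge in probability to a nonnegative solution. This applies, for example, to the Lipschitz approximations just used.

\subsection{Open questions}

The planar martingale of \cite{CR} is not a strong solution, yet its filtration is generated by a different Brownian motion. We do not know whether the filtration of the super-stable process is likewise generated by some other white noise. Our proof does not exclude this, because the estimate of the outer mass requires $W$ and $W'$ to be uncorrelated on disjoint sets.

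Our construction also depends on the jumps of $\cL$, through the last term in \eqref{eq:sub}. That term is absent for the Laplacian, so the method does not locate the threshold for nonnegative solutions when $\alpha=2$.

\begin{thebibliography}{99}

\bibitem{BMP} K.~Burdzy, C.~Mueller and E.~Perkins. Nonuniqueness for nonnegative solutions of parabolic stochastic partial differential equations. \emph{Illinois J. Math.} 54 (2010).

\bibitem{CK} L.~Chen and K.~Kim. On comparison principle and strict positivity of solutions to the nonlinear stochastic fractional heat equations. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).

\bibitem{Chen} Y.-T.~Chen. Pathwise nonuniqueness for the SPDEs of some super-Brownian motions with immigration. \emph{Ann. Probab.} 43 (2015).

\bibitem{CR} A.~M.~G.~Cox and B.~A.~Robinson. SDEs with no strong solution arising from a problem of stochastic control. arXiv:2205.02519 (2022).

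\bibitem{Hub} F.~Huber. Pathwise non-uniqueness of the rough CIR and the rough Heston model. arXiv:2612.01310 (2026).

\bibitem{Hug} T.~Hughes. The density of the $(\alpha,d,\beta)$-superprocess and singular solutions to a fractional non-linear PDE. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} (2022).

\bibitem{KS} N.~Konno and T.~Shiga. Stochastic partial differential equations for some measure-valued diffusions. \emph{Probab. Theory Related Fields} 79 (1988).

\bibitem{Kurtz} T.~G.~Kurtz. Weak and strong solutions of general stochastic models. \emph{Electron. Commun. Probab.} 19 (2014).

\bibitem{LS} P.-S.~Li and Z.~Sun. Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion. arXiv:2612.17220 (2026).

\bibitem{LXY} P.-S.~Li, J.~Xiong and X.~Yang. Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient. arXiv:2611.26544 (2026).

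\bibitem{MMP} C.~Mueller, L.~Mytnik and E.~Perkins. Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients. \emph{Ann. Probab.} 42 (2014).

\bibitem{MP} L.~Mytnik and E.~Perkins. Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case. \emph{Probab. Theory Related Fields} 149 (2011).

\bibitem{MS} L.~Mytnik and T.~S.~Salisbury. Uniqueness for Volterra-type stochastic integral equations. arXiv:1502.05513 (2015).

\bibitem{Neu} E.~Neuman. Pathwise nonuniqueness in the rough Heston model. arXiv:2612.02277 (2026).

\bibitem{Shi} T.~Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \emph{Canad. J. Math.} 46 (1994).

\bibitem{Tsi} B.~Tsirelson. Triple points: from non-Brownian filtrations to harmonic measures. \emph{Geom. Funct. Anal.} 7 (1997).

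\bibitem{Walsh} J.~B.~Walsh. An introduction to stochastic partial differential equations. \emph{Lecture Notes in Math.} 1180, Springer (1986).

\bibitem{War} J.~Warren. On the joining of sticky Brownian motion. \emph{S\'eminaire de Probabilit\'es XXXIII}, Springer (1999).

\bibitem{XZ} J.~Xiong and J.~Zheng. Pathwise nonuniqueness for fractional Volterra equations in the subcritical regime. arXiv:2612.05782 (2026).

\bibitem{Ker} When does pathwise uniqueness fail for stochastic Volterra equations? A kernel criterion and the Mytnik--Salisbury threshold. Preprint, arXiv:2612.11270 (2026).

\end{thebibliography}

\end{document}
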